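\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\loc}{{\rm loc}}
\newcommand{\uloc}{{\rm uloc}}
\newcommand{\Uss}{U^{\rm ss}}
\newcommand{\UR}{U^{\rm R}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\osc}{osc}
\numberwithin{equation}{section}

\title[Systems of conservation laws with critical dissipation]{Global regularity and long-time behavior for systems of conservation laws with critical dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The critical dissipation $\Lambda=(-\p_x^2)^{1/2}$ prevents shocks in scalar conservation laws. We study the same question for hyperbolic systems. For the $p$-system of gas dynamics, with any adiabatic exponent $\gamma\ge1$, and for one-dimensional elasticity, we prove that smooth data of arbitrary size generate global smooth solutions. The density stays uniformly away from vacuum, and the gradient decays like $1/t$. In elasticity it suffices to dissipate the momentum alone, provided that the waves are underdamped. We construct self-similar solutions for all Riemann data. When the jump is small, we show that they attract all solutions with the same limits at infinity. Finally, we exhibit a symmetric hyperbolic $2\times2$ system for which a bounded smooth solution develops a jump in finite time despite the critical dissipation.
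\end{abstract}

\maketitle

\section{Introduction}

We begin with the $p$-system, which governs one-dimensional gas dynamics and elasticity in Lagrangian coordinates, and add critical non-local dissipation:
\begin{equation}\label{eq:psystem}
\p_t v-\p_x u+\nu\Lambda v=0,\qquad \p_t u+\p_x p(v)+\nu\Lambda u=0.
\end{equation}
Here $x\in\R$, $\nu>0$, and $\Lambda=(-\p_x^2)^{1/2}$. The unknown is $U=(v,u)$, where $v$ is the specific volume or strain and $u$ is the velocity. The scaling
\begin{equation}\label{eq:scaling}
U\to U(\lambda x,\lambda t)
\end{equation}
preserves~\eqref{eq:psystem}, so dissipation gains no advantage over wave steepening at small scales. The energy is supercritical for this scaling.

The usual model of this competition is the critical Burgers equation. Its solutions form no shocks in finite time~\cite{KNS}, and Albritton and Beekie~\cite{AB} showed that shock-like solutions spread out self-similarly as $t\to+\infty$. \emph{Are these predictions correct for the systems which the Burgers equation is meant to model?} We prove that shocks are indeed absent from~\eqref{eq:psystem}, in finite and in infinite time, and that they can form in other systems.

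Let $p$ be smooth on an open interval $I$, with $p'<0$. Let $c=\sqrt{-p'}$ be the sound speed and $\Omega=I\times\R$ the state space. We assume one of the following:
\begin{itemize}
\item[(G)] (Gas dynamics) $I=(0,+\infty)$, $c$ is non-increasing, $c(v)\to0$ as $v\to+\infty$, and $\int_0^1c\,dv=+\infty$.
\item[(E)] (Elasticity) For some $v_*\in I$, $c$ is non-increasing for $v\le v_*$ and non-decreasing for $v\ge v_*$, and $\int c\,dv$ diverges at both ends of $I$.
\end{itemize}
The pressures $p=v^{-\gamma}$, $\gamma\ge1$, satisfy (G), and the stress $-p=v+v^3$ satisfies (E).

We write $C_b^\infty$ for the functions which are bounded together with all their derivatives. Initial data are \emph{admissible} if they belong to $C_b^\infty(\R)$ and take values in a compact subset of $\Omega$. A \emph{smooth solution} on a time interval $J$ is a solution which has these two properties on $\R\times J'$ for every compact interval $J'\subset J$. Our main result is the following.

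\begin{theorem}[Global regularity]\label{thm:main}
Assume {\rm(G)} or {\rm(E)}, and let $\nu>0$. Every admissible $U_0$ generates a unique smooth solution of~\eqref{eq:psystem} on $[0,+\infty)$. It remains in a compact set $K\subset\Omega$ for all time, and
\begin{equation}\label{eq:decay}
\norm{\p_x^kU(\cdot,t)}_{L^\infty(\R)}\le C_kt^{-k},\qquad t>0,\quad k\ge1.
\end{equation}
The set $K$ and the constants $C_k$ depend only on $p$, $\nu$, and a compact subset of $\Omega$ containing the range of $U_0$.
\end{theorem}

In case (G), the density $1/v$ is therefore bounded above and below uniformly in time. By~\eqref{eq:decay}, there are no non-constant admissible traveling waves.

In physical models, viscosity acts only on the momentum:
\begin{equation}\label{eq:physical}
\p_tv-\p_xu=0,\qquad \p_tu+\p_xp(v)+\nu\Lambda u=0.
\end{equation}
This is the quasilinear wave equation $\p_t^2y+\nu\Lambda\p_ty+\p_xp(\p_xy)=0$ for the displacement $y$. Its linear waves oscillate, or are \emph{underdamped}, exactly when $\nu<2c$.

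\begin{theorem}[Dissipation of momentum only]\label{thm:physical}
Assume {\rm(E)} and $0<\nu<2c(v_*)$. Let $(v_0,u_0)$ be admissible, with $v_0$ periodic or $v_0-\bar v\in L^2(\R)$ for a constant $\bar v$. Then~\eqref{eq:physical} has a unique smooth solution on $[0,+\infty)$. It remains in a compact subset of $\Omega$ and satisfies~\eqref{eq:decay}, with constants depending on the data.
\end{theorem}

We turn to shock-like data for~\eqref{eq:psystem}. Given $U_\pm\in\Omega$, let $\UR(x)=U_\pm$ for $\pm x>0$. A \emph{Riemann solution} is a smooth solution on $(0,+\infty)$ which takes values in one compact subset of $\Omega$ and converges to $\UR$ in $L^1_\loc(\R)$ as $t\to0^+$.

\begin{theorem}[Long-time behavior]\label{thm:longtime}
Assume {\rm(G)} or {\rm(E)}, and let $\nu>0$.
\begin{enumerate}
\item[(i)] For all $U_\pm\in\Omega$, the system~\eqref{eq:psystem} has a Riemann solution $\Uss$ which is invariant under~\eqref{eq:scaling}.
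\item[(ii)] For each compact $K_0\subset\Omega$ there is $\delta>0$ with the following property. If $U_\pm\in K_0$ and $|U_+-U_-|\le\delta$, then $\Uss$ is the only Riemann solution, and
\[
\norm{U(\cdot,t)-\Uss(\cdot,t)}_{L^\infty(\R)}\to0\quad\text{as }t\to+\infty
\]
for every admissible $U_0$ with $U_0(x)\to U_\pm$ as $x\to\pm\infty$.
\end{enumerate}
\end{theorem}

The perturbation $U_0-\UR$ in (ii) may be arbitrarily large.

These results rest on a regularity theorem for general systems
\begin{equation}\label{eq:system}
\p_tU+\p_xf(U)+\Lambda U=0,
\end{equation}
where $f$ is smooth on an open convex set $\Omega\subset\R^N$. We always assume that there is a smooth entropy pair $(\eta,q)$ on $\Omega$, that is, $\nabla q=\nabla\eta\,Df$, with $D^2\eta>0$. Let $K\subset\Omega$ be convex. We call a continuous function $W\colon K\to\R$ a \emph{convex Riemann invariant} if, for each $a\in K$, there is a left eigenvector $\ell$ of $Df(a)$ such that
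\begin{equation}\label{eq:cri}
W(b)\ge W(a)+\ell\cdot(b-a)\quad\text{for all }b\in K.
\end{equation}

\begin{theorem}[Regularity criterion]\label{thm:general}
Let $K\subset\Omega$ be compact and convex. Suppose that $W_1,\dots,W_d$ are convex Riemann invariants on $K$ and that the map $W=(W_1,\dots,W_d)$ is finite-to-one. Then every smooth solution of~\eqref{eq:system} on $(0,T)$ with values in $K$ satisfies~\eqref{eq:decay} for $t<T$. The constants depend only on $f$, $\eta$, $W$, and $K$.
\end{theorem}

For example, suppose that a $2\times2$ system has Riemann coordinates $w_1,w_2$ whose level curves have non-zero curvature on $K$. Then one may take $W_i=e^{\kappa_iw_i}$, with $|\kappa_i|$ large and of the appropriate sign. This covers polytropic gas dynamics in Eulerian coordinates as long as the solution stays away from vacuum.

The hypothesis on Riemann invariants cannot be omitted:

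\begin{theorem}[Shock formation]\label{thm:blowup}
There exists $\phi\in C_0^\infty(\R^2)$ such that the symmetric hyperbolic system~\eqref{eq:system} with $f=\nabla\phi$ has the smooth solution
\begin{equation}\label{eq:blowup}
U(x,t)=V\Big(\frac{x}{1-t}\Big),\qquad V(y)=\Big(\arctan y+\frac{2y}{1+y^2},\ \frac1{1+y^2}\Big)
\end{equation}
on $[0,1)$. The system has the entropy $|U|^2/2$, and it is strictly hyperbolic and genuinely nonlinear near the closure of the range of $U$. As $t\to1^-$, the solution converges for $x\neq0$ to the discontinuous function $(\frac\pi2\operatorname{sgn}x,0)$.
\end{theorem}

\subsection*{Comparison with existing literature}

\textit{Regularity theory}.
For the Burgers equation with dissipation $\Lambda^s$, shocks can form when $s<1$ and cannot when $s\ge1$; see~\cite{ADV,KNS,DDL}. The critical case, like the critical SQG equation, has been treated by moduli of continuity~\cite{KNV,KNS}, De Giorgi's method~\cite{CV,CC}, barriers~\cite{Sil1,Sil2}, and nonlinear maximum principles~\cite{CoVi}. These arguments use two-sided maximum principles for a scalar quantity. The Riemann invariants of~\eqref{eq:psystem} satisfy only one-sided inequalities. For the Laplacian, such inequalities yield invariant regions~\cite{CCS}, and bounded solutions are then smooth because the problem is subcritical. Theorem~\ref{thm:blowup} shows that this last implication fails for $\Lambda$.

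\textit{Systems with fractional dissipation}.
The best studied example is the Euler alignment system. Without pressure, it has a transported quantity and is globally regular in one dimension~\cite{ST,DKRT}. With pressure, there is a local theory for large data~\cite{CTT,Ang} and a global theory for small data~\cite{CTT,BMTX,BTX}. For large data and purely non-local dissipation of order $s\in(5/3,2)$, Constantin, Drivas, and Shvydkoy~\cite{CDS} proved that regularity persists as long as no vacuum forms. The dissipation in those papers is weighted by the density, and our theorems do not apply to it. We are not aware of an earlier large-data regularity theorem at the critical order for a compressible system with pressure.

\textit{Long-time behavior}.
For scalar equations, convergence to self-similar solutions was proved in~\cite{AIK} for rarefaction data and in~\cite{AB}, with optimal rates, for general data with limits at infinity. There the self-similar solution comes from the uniqueness of entropy solutions, and its stability from a localized $L^1$ contraction. Neither tool is available for~\eqref{eq:psystem}. We construct $\Uss$ from \emph{a priori} estimates and a fixed point theorem, in the spirit of Jia and \v{S}ver\'ak~\cite{JS}, passing through discretely self-similar solutions as in~\cite{BT}. Self-similar viscous Riemann solutions also arise from Dafermos's time-dependent viscosity $\varepsilon t\p_x^2$~\cite{Daf}.

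We leave open the stability of $\Uss$ for large jumps, and the regularity of~\eqref{eq:physical} when overdamped states are present, as they are for polytropic gases.

\subsection*{Main idea}

If $W$ is a convex Riemann invariant and $L$ bounds the characteristic speeds, then $w=W(U)$ satisfies
\begin{equation}\label{eq:sub}
\p_tw-L|\p_xw|+\Lambda w\le0.
\end{equation}
This inequality gives no modulus of continuity. However, we show that for each point $(x_0,t_0)$ there is a function $m$ of time alone such that
\begin{equation}\label{eq:diniintro}
\int_0^{t_0}\!\int_\R\frac{|w(x,t)-m(t)|}{(x-x_0)^2+(t-t_0)^2}\,dx\,dt\le C(L)\osc w.
\end{equation}
We obtain~\eqref{eq:diniintro} by summing a weak Harnack inequality, essentially due to Silvestre~\cite{Sil1}, over all dyadic scales. We use it in two ways:
\begin{enumerate}
\item \emph{to find a good scale}. Each dyadic scale carries the same weight in~\eqref{eq:diniintro}. Hence, after a bounded number of scales, all the Riemann invariants are nearly constant in the mean. From that scale on, the entropy inequality lets us compare $U$ with solutions of a constant coefficient system.
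\item \emph{to exclude vacuum}. The first equation in~\eqref{eq:psystem} expresses $v$ as a space-time singular integral of $u$, so a bound on $u$ does not bound $v$. But the kernel is dominated by the weight in~\eqref{eq:diniintro}, and $2u$ is a difference of two convex Riemann invariants.
\end{enumerate}
The idea of applying a weak Harnack inequality to convex functions of a vector-valued solution goes back to Caffarelli~\cite{Caf}; see~\cite{CaDa} for non-local elliptic systems.

For Theorem~\ref{thm:physical}, we use the effective velocity $u+\frac\nu2Hv$, where $H$ is the Hilbert transform. Since $H^2=-1$, it turns~\eqref{eq:physical} into~\eqref{eq:psystem} with viscosity $\nu/2$ and pressure $p(v)+\nu^2v/4$. This is a non-local version of a change of variables known from Slemrod's work on viscosity and capillarity~\cite{Sle}. A related effective velocity appears in~\cite{CDS}. For Theorem~\ref{thm:blowup}, we choose the solution first and read off the flux, as is customary for counterexamples in elliptic systems~\cite{MS}.

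\section{Preliminaries}

Throughout this section we consider~\eqref{eq:system}. The existence of the entropy pair implies that $D^2\eta\,Df$ is symmetric. We use
\[
\Lambda g(x)=\frac1\pi\,{\rm p.v.}\!\int_\R\frac{g(x)-g(y)}{|x-y|^2}\,dy,\qquad D[g](x)=\int_\R\frac{|g(x)-g(y)|^2}{|x-y|^2}\,dy.
\]
The Poisson kernel $P_r(x)=r/(\pi(x^2+r^2))$ has unit mass and satisfies $\Lambda P_r=-\p_rP_r$. Direct computation gives
\begin{equation}\label{eq:poisson}
|P_r'|\le P_r/r,\qquad|\Lambda P_r|\le P_r/r.
\end{equation}
We write $Q_r=[-r,r]\times[-r,0]$. Integrals without limits are over $\R$.

The local theory follows the energy method in uniformly local spaces~\cite{Kato}.

\begin{proposition}[Local well-posedness]\label{pro:local}
Each admissible $U_0$ generates a unique smooth solution on a maximal interval $[0,T_*)$. Let $T\le T_*$ be finite. If $U$ stays in a compact subset of $\Omega$ and $\norm{U(\cdot,t)}_{C^2}\le R$ on $[0,T)$, then $T<T_*$, and each derivative of $U$ is bounded on $[0,T]$ in terms of the compact set, $R$, $T$, and finitely many derivatives of $U_0$. These hypotheses hold for some $T>0$, with $T$, $R$, and the compact set depending only on $\norm{U_0}_{C^3}$ and a compact subset of $\Omega$ containing the range of $U_0$.
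\end{proposition}

\begin{proof}
Add $\varepsilon\p_x^2U$ to the right side of~\eqref{eq:system}, where $0\le\varepsilon\le1$. For $\varepsilon>0$ the problem is semilinear and locally solvable by contraction. Assume the stated bounds on $U$, and let $\omega=P_1(\cdot-x_0)$ and $\Sigma=\omega D^2\eta(U)$. Then
\[
|\p_t\Sigma|+|\p_x\Sigma|+|\p_x^2\Sigma|+|\Lambda\Sigma|\le C_R\,\omega.
\]
For the last term, split the integral at $|x-y|=1$ and use $P_1*P_1\le2P_1$. Since $\Sigma\ge0$, every $V\in C_b^\infty$ satisfies
\[
2\Sigma V\cdot(\Lambda-\varepsilon\p_x^2)V\ge\Sigma:(\Lambda-\varepsilon\p_x^2)(V\otimes V).
\]
As $\Sigma\,Df(U)$ is symmetric, solutions of $\p_tV+Df(U)\p_xV+\Lambda V=\varepsilon\p_x^2V+F$ therefore obey
\[
\frac d{dt}\int\Sigma V\cdot V\,dx\le C_R\int(|V|^2+|F|^2)\,\omega\,dx.
\]
Take $V=\p_x^jU$ with $j\le k$. Moser's commutator estimate on unit intervals gives $\norm F_{L^2_\uloc}\le C_{R,k}(1+\norm U_{H^k_\uloc})$. We integrate in time, take the supremum over $x_0$, and apply Gr\"onwall's inequality. This bounds $\norm U_{H^k_\uloc}$ independently of $\varepsilon$. Since $H^3_\uloc\subset C^2$ and $|\p_tU|\le C_R$, a continuity argument gives a time of existence independent of $\varepsilon$, and we may let $\varepsilon\to0^+$. The same estimates with $\varepsilon=0$ give the continuation statement. For uniqueness, take $V$ to be the difference of two solutions, so that $|F|\le C|V|$.
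\end{proof}

In the next two lemmas, $K\subset\Omega$ is compact and convex, and constants may depend on $f,\eta,K$. Let $\eta(b|a)=\eta(b)-\eta(a)-\nabla\eta(a)\cdot(b-a)$. This is convex in $b$ and comparable to $|b-a|^2$ on $K\times K$.

\begin{lemma}[Entropy inequality]\label{lem:entropy}
Let $U$ be a smooth solution on $[s,s+r]$ with values in $K$, and let $a\in K$. Then
\begin{equation}\label{eq:caccioppoli}
\sup_{s\le t\le s+r}\int|U(\cdot,t)-a|^2P_r\,dx+\int_s^{s+r}\!\!\int D[U]P_r\,dx\,dt\le C\int|U(\cdot,s)-a|^2P_r\,dx.
\end{equation}
\end{lemma}

\begin{proof}
Let $e=\eta(U|a)$ and $j=q(U)-q(a)-\nabla\eta(a)\cdot(f(U)-f(a))$. Then $|j|\le Ce$, since $j$ vanishes to second order at $U=a$. Multiplying~\eqref{eq:system} by $\nabla\eta(U)-\nabla\eta(a)$ gives
\begin{equation}\label{eq:entropy}
\p_te+\p_xj+\Lambda e=-\frac1\pi\int\frac{\eta(U(y,t)|U(x,t))}{|x-y|^2}\,dy\le-C^{-1}D[U].
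\end{equation}
Integrate against $P_r$, and use~\eqref{eq:poisson} and Gr\"onwall's inequality.
\end{proof}

Let $A=Df(a)$ with $a\in K$. Since $D^2\eta(a)$ symmetrizes $A$, we have $A=\sum\lambda_i\Pi_i$, with real eigenvalues and spectral projections bounded uniformly in $a$. The fundamental solution of $\p_t+A\p_x+\Lambda$ is $G_t(x)=\sum P_t(x-\lambda_it)\Pi_i$, and
\begin{equation}\label{eq:kernel}
|G_t(x)|\le CP_t(x),\qquad|G_t'(x)|\le Ct(|x|+t)^{-3}.
\end{equation}
If $V,F\in C_b^\infty$ and $\p_tV+A\p_xV+\Lambda V=\p_xF$ on $J=[s,s']$, then
\begin{equation}\label{eq:duhamel}
V(\cdot,t)=G_{t-s}*V(\cdot,s)+\cT F(\cdot,t),\qquad\cT F(\cdot,t)=\int_s^tG_{t-\tau}*\p_xF(\cdot,\tau)\,d\tau.
\end{equation}

\begin{lemma}[Constant coefficients]\label{lem:linear}
If $|J|\le1$, then
\[
\norm{\cT F}_{L^2((-1,1)\times J)}\le C\norm F_{L^2((-3,3)\times J)}+C\int_J\int|F|P_1\,dx\,dt.
\]
\end{lemma}

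\begin{proof}
Let $\chi\in C_0^\infty((-3,3))$ equal $1$ on $[-2,2]$. The space-time multipliers $i\xi/(i\tau+i\lambda_i\xi+|\xi|)$ have modulus at most $1$, so Plancherel's theorem bounds $\cT(\chi F)$. By~\eqref{eq:kernel}, the last term bounds $\cT((1-\chi)F)$ pointwise for $|x|\le1$.
\end{proof}

We now make~\eqref{eq:sub} precise. A bounded continuous function $w$ on $\R\times[s,s']$ is an \emph{$L$-subsolution} if, for each $z_0\in\R\times(s,s']$, there is $g\in C_b^\infty(\R\times[s,s'])$ such that $g\le w$, $g(z_0)=w(z_0)$, and
\[
\p_tg-L|\p_xg|+\Lambda g\le0\quad\text{at }z_0.
\]
This notion is invariant under translations and~\eqref{eq:scaling}.

\begin{lemma}[Maximum principle]\label{lem:max}
Let $U$ be a smooth solution on $[s,s']$, and suppose that the eigenvalues of $Df(U)$ lie in $[-L,L]$. If $W$ is a convex Riemann invariant on a set containing the closure of the range of $U$, then $w=W(U)$ is an $L$-subsolution, and $w\le\sup w(\cdot,s)$.
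\end{lemma}

\begin{proof}
Take $g=w(z_0)+\ell\cdot(U-U(z_0))$, with $\ell$ given by~\eqref{eq:cri} at $a=U(z_0)$. If $\lambda$ is the corresponding eigenvalue, then $\p_tg+\lambda\p_xg+\Lambda g=0$ at $z_0$. This proves the first claim.

The function $\zeta=\log(1+x^2)$ satisfies $|\zeta'|\le1$ and $\Lambda\zeta=-2/(1+x^2)$. Suppose that $w-\varepsilon(\zeta+(L+3)(t-s))$ attains its maximum at a point $z_0$ with time larger than $s$. The corresponding $g$ then satisfies $\p_tg\ge\varepsilon(L+3)$, $|\p_xg|\le\varepsilon$, and $\Lambda g\ge-2\varepsilon$ at $z_0$, which is impossible. Let $\varepsilon\to0^+$.
\end{proof}

The next lemma is a version of the point estimate of Silvestre~\cite{Sil1,Sil2}; see also~\cite{CLD}. We follow his barrier argument and keep track of the linear dependence on the tail.

\begin{lemma}[Weak Harnack inequality]\label{lem:harnack}
Let $w$ be an $L$-subsolution on $\R\times[-1,0]$, and let $h=M-w$ with $M\ge\sup_{Q_1}w$. Set $b=\sup_t\int h_-(\cdot,t)P_1\,dx$. Then
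\[
\int_{-1}^{-1/2}\!\!\int|h|P_1\,dx\,dt\le C(L)\Big(\inf_{Q_{1/2}}h+b\Big).
\]
\end{lemma}

\begin{proof}
Fix $\beta\in C_0^\infty((-3/4,3/4))$ with $0\le\beta\le1$ and $\beta=1$ on $[-1/2,1/2]$. Wherever $\beta=0$, we have $\beta'=0$ and $\Lambda\beta<0$. By compactness, there are $\delta\in(0,1/2)$ and $\kappa>0$, depending only on $L$, such that
\begin{equation}\label{eq:barrier}
L|\beta'|+\Lambda\beta+\delta\le\kappa\beta\quad\text{on }[-1,1].
\end{equation}
Let $\mathcal I(t)=\int h_+(\cdot,t)P_1\,dx$, and let $\mu\ge0$ solve $\mu'+\kappa\mu=\delta\mathcal I$ with $\mu(-1)=0$. We claim that, for every $\varepsilon>0$,
\begin{equation}\label{eq:claim}
h-\mu\beta>-(32b+\varepsilon)(t+2)\quad\text{on }Q_1.
\end{equation}
Otherwise, equality holds for the first time at some $z_0=(x_0,t_0)$ with $t_0>-1$. Since $h\ge0$ on $Q_1$, we have $\beta(x_0)>0$, and so $|x_0|<3/4$. Let $g$ be the function associated with $w$ at $z_0$, and set $\tilde h=M-g\ge h$ and $\varphi=\tilde h-\mu\beta$. At $z_0$,
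\[
\varphi<0,\qquad\p_x\varphi=0,\qquad\p_t\varphi\le-32b-\varepsilon.
\]
Let $\psi(y)=\varphi(y,t_0)-\varphi(z_0)+h_-(y,t_0)$. Then $\psi\ge h_+-\mu\beta$ on $\R$ at time $t_0$. Moreover, $\psi\ge0$: for $|y|\le1$ this follows from minimality, and for $|y|>1$ from $\beta=0$. The kernel $1/(\pi|x_0-y|^2)$ is at least $P_1(y)/2$ everywhere, and at most $32P_1(y)$ for $|y|\ge1$, where $h_-$ is supported. Therefore
\[
-\Lambda\varphi(z_0)=\frac1\pi\int\frac{\psi(y)-h_-(y,t_0)}{|x_0-y|^2}\,dy\ge\delta(\mathcal I-\mu)(t_0)-32b.
\]
Together with~\eqref{eq:barrier}, this gives, at $z_0$,
\[
0\le\p_t\tilde h+L|\p_x\tilde h|+\Lambda\tilde h\le\mu'\beta+\mu(L|\beta'|+\Lambda\beta+\delta)-\delta\mathcal I-\varepsilon\le\delta\mathcal I(\beta-1)-\varepsilon<0.
\]
This contradiction proves~\eqref{eq:claim}. On $Q_{1/2}$ we obtain $h+64b\ge\mu\ge\delta e^{-\kappa}\int_{-1}^{-1/2}\mathcal I\,dt$. The lemma follows, since $\int|h|P_1\,dx\le\mathcal I+b$.
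\end{proof}

\begin{proposition}[Dini estimate]\label{pro:dini}
Let $w$ be an $L$-subsolution on $\R\times[s,t_0]$ and let $x_0\in\R$. There is a bounded measurable function $m$ such that
\begin{equation}\label{eq:dini}
\int_0^{t_0-s}\!\!\int|w(x_0+x,t_0-r)-m(r)|\,P_r(x)\,dx\,\frac{dr}r\le C(L)\osc w,
\end{equation}
where $\osc w=\sup w-\inf w$.
\end{proposition}

\begin{proof}
We may assume $(x_0,t_0)=(0,0)$ and $s=-1$. Let $M_{-1}=\sup w$, and let $M_k=\sup_{Q_{2^{-k}}}w$ for $k\ge0$. The numbers $d_k=M_k-M_{k+1}$ are non-negative, and their sum is at most $\osc w$.

For $k\ge0$, we apply Lemma~\ref{lem:harnack} to $h_k(y,t)=M_k-w(2^{-k}y,2^{-k}t)$. Its infimum over $Q_{1/2}$ is $d_k$. For $t\in[-1,0]$, we have $-h_k\le M_j-M_k$ when $0\le j\le k$ and $|y|\le2^{k-j}$, and $-h_k\le M_{-1}-M_k$ everywhere. Thus
\[
(h_k)_-(y,t)\le\sum_{i=-1}^{k-1}d_i\,\mathbf 1_{\{|y|>2^{k-i-1}\}}.
\]
Since $\int_{|y|>R}P_1\,dy\le1/R$, we conclude that
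\[
\int_{-1}^{-1/2}\!\!\int|h_k|P_1\,dy\,dt\le C(L)\sum_{i=-1}^k2^{i-k}d_i.
\]
Set $m(r)=M_k$ for $2^{-k-1}<r\le2^{-k}$. The contribution of this interval to~\eqref{eq:dini} is at most four times the left side above. Summing in $k$ completes the proof.
\end{proof}

\section{Proof of main results}

\subsection*{Proof of Theorem~\ref{thm:general}}

After shifting and shortening the time interval, we may assume that $U$ is smooth on $[0,T]$. Fix $(x_0,t_0)$ with $t_0>0$. In Steps~1--3 we replace $U$ by $U(x_0+t_0x,t_0+t_0t)$, which is a smooth solution on $[-1,0]$. Define the excess
\[
E(r)=\min_{a\in\R^N}\int|U(x,-r)-a|^2P_r(x)\,dx,\qquad0<r\le1.
\]
The minimizer is an average of $U$, so it belongs to $K$.

\medskip
\textit{Step 1. A good scale}.
We claim that for each $\varepsilon>0$ there is an integer $n$, independent of $U$, such that $E(r)\le\varepsilon$ for some $r\in[2^{-n},1]$.

Let $V_r(y)=U(ry,-r)$. Proposition~\ref{pro:dini} (Dini estimate), applied to each $W_i(U)$, gives an $\R^d$-valued function $m$ with
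\[
\int_0^1\!\!\int|W(V_r)-m(r)|P_1\,dy\,\frac{dr}r\le C.
\]
For $0<R\le1$, Lemma~\ref{lem:entropy} (Entropy inequality) on $[-R,0]$ gives
\[
\int_{R/2}^R\int D[V_r]P_1\,dy\,\frac{dr}r=\int_{R/2}^R\int D[U](x,-r)P_r(x)\,dx\,dr\le C.
\]
We average over $[2^{-n},1]$ with respect to $dr/r$. For every $n\geq1$, we find $r$ in this interval such that
\begin{equation}\label{eq:good}
n\int|W(V_r)-m(r)|P_1\,dy+\int D[V_r]P_1\,dy\le C,
\end{equation}
with $C$ independent of $n$ and $U$.

If the claim fails, we obtain functions $V^{(n)}\colon\R\to K$ and vectors $m^{(n)}$ which satisfy~\eqref{eq:good} and $\min_a\int|V^{(n)}-a|^2P_1\,dy>\varepsilon$. The vectors are bounded, and the functions are bounded in $H^{1/2}_\loc$. Along a subsequence, $m^{(n)}\to\bar m$ and $V^{(n)}\to V\in H^{1/2}_\loc$ almost everywhere. Then $W(V)=\bar m$ almost everywhere, so $V$ takes finitely many values. The indicator function of each level set is a Lipschitz function of $V$ and hence lies in $H^{1/2}_\loc(\R)$. An indicator function in this space is constant~\cite{Bre}. Thus $V$ is constant, and dominated convergence gives a contradiction.

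\medskip
\textit{Step 2. Decay of a small excess}.
We claim that there are $\theta\in(0,1/4)$ and $\varepsilon_0>0$ such that
\begin{equation}\label{eq:excess}
E(r)\le\varepsilon_0\quad\Longrightarrow\quad E(\rho)\le E(r)/2\ \text{ for some }\rho\in[\theta r,2\theta r].
\end{equation}
By scaling, take $r=1$. Let $a$ be the minimizer for $E(1)$, and set
\[
V=U-a,\qquad A=Df(a),\qquad F=AV-f(U)+f(a).
\]
Then $|F|\le C|V|^2$, and~\eqref{eq:duhamel} gives $V=Y+\cT F$ with $Y(\cdot,t)=G_{t+1}*V(\cdot,-1)$. On $(-3,3)$ we have the interpolation inequality $\norm V_{L^4}^4\le C\norm V_{L^2}^2\norm V_{H^{1/2}}^2$. Hence~\eqref{eq:caccioppoli} and Lemma~\ref{lem:linear} yield
\[
\norm{\cT F}_{L^2(Q_1)}\le CE(1).
\]
In particular, $\norm{\cT F(\cdot,-\rho)}^2_{L^2(-1,1)}\le C\theta^{-1}E(1)^2$ for some $\rho\in[\theta,2\theta]$. By~\eqref{eq:kernel}, we also have $|Y|^2+|\p_xY|^2\le CE(1)$ on $[-1,1]\times[-1/2,0]$.

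We test $E(\rho)$ with the constant $a+Y(0,-\rho)$. Since $\int_{-1}^1x^2P_\rho\,dx\le\rho$, $P_\rho\le1/\rho$, and $P_\rho\le2\rho P_1$ for $|x|\ge1$, we obtain
\begin{align*}
E(\rho)&\le C\rho E(1)+\frac2\rho\norm{\cT F(\cdot,-\rho)}_{L^2(-1,1)}^2+C\rho\int\big(|V(\cdot,-\rho)|^2+E(1)\big)P_1\,dx\\
&\le C\theta E(1)+C\theta^{-2}E(1)^2,
\end{align*}
where we used~\eqref{eq:caccioppoli} again. Choosing $\theta$ small, and then $\varepsilon_0$ small, proves~\eqref{eq:excess}.

\medskip
\textit{Step 3. H\"older continuity}.
Steps~1 and~2 give scales $r_0\in[2^{-n},1]$ and $r_{j+1}\in[\theta r_j,2\theta r_j]$ with $E(r_j)\le2^{-j}\varepsilon_0$. Define $\alpha\in(0,1)$ by $\theta^{2\alpha}=1/2$. Then $E(r_j)\le Cr_j^{2\alpha}$. By~\eqref{eq:caccioppoli}, for each $r\in(0,1]$ there is $a_r\in K$ with
\begin{equation}\label{eq:campanato}
\sup_{-r\le t\le0}\frac1r\int_{-r}^r|U(x,t)-a_r|^2\,dx\le Cr^{2\alpha}.
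\end{equation}
Return to the original variables. Since $(x_0,t_0)$ was arbitrary, Campanato's criterion gives $[U(\cdot,t)]_{C^\alpha}\le Ct^{-\alpha}$. Combining this with~\eqref{eq:campanato}, we see that $U(x_0,t_0)$ and $U(x_0,t_0-rt_0)$ are both within $Cr^\alpha$ of $a_r$ when $r\le1/2$. Consequently,
\begin{equation}\label{eq:holder}
|U(x_0-y,t_0-s)-U(x_0,t_0)|\le C\Big(\frac{|y|+s}{t_0}\Big)^\alpha,\qquad y\in\R,\quad0\le s\le t_0/2.
\end{equation}

\medskip
\textit{Step 4. Higher derivatives}.
Let $X_k=\sup_{0<t\le T}t^k\norm{\p_x^kU(\cdot,t)}_{L^\infty}$, which is finite. Let $k\ge1$, and assume inductively that $X_0,\dots,X_{k-1}\le C$. With $A=Df(U(x_0,t_0))$, the function $V=\p_x^kU$ solves
\[
\p_tV+A\p_xV+\Lambda V=\p_x\big[(A-Df(U))V\big]-\p_xR_k,\qquad R_k=\p_x^kf(U)-Df(U)\p_x^kU.
\]
Here $R_1=0$. For $k\ge2$, each term of $\p_xR_k$ is a bounded coefficient times a product of derivatives of $U$ of total order $k+1$. Each factor has order at most $k$, and at most one has order $k$. Thus $|\p_xR_k|\le Ct^{-k-1}(1+X_k)$.

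Apply~\eqref{eq:duhamel} on $[t_0-\kappa t_0,t_0]$, where $0<\kappa\le1/2$. Except in the term containing $R_k$, move one derivative onto the kernel. By~\eqref{eq:kernel} and~\eqref{eq:holder},
\begin{align*}
t_0^k|V(x_0,t_0)|&\le\frac C\kappa+CX_k\int_0^{\kappa t_0}\!\!\int\frac{s}{(|y|+s)^3}\Big(\frac{|y|+s}{t_0}\Big)^\alpha dy\,ds+C\kappa(1+X_k)\\
&\le C\kappa^{-1}+C\kappa^\alpha X_k.
\end{align*}
Take the supremum over $(x_0,t_0)$ and choose $\kappa$ small. This gives $X_k\le C$. \qed

\subsection*{Proof of Theorems~\ref{thm:main} and~\ref{thm:physical}}

Replacing $t$, $u$, $p$ by $\nu t$, $u/\nu$, $p/\nu^2$, we may assume $\nu=1$ in~\eqref{eq:psystem}. Then~\eqref{eq:psystem} has the form~\eqref{eq:system}, with
\[
f=(-u,p(v)),\qquad\eta=\frac{u^2}2-\int^vp,\qquad q=up(v).
\]
The eigenvalues of $Df$ are $\pm c(v)$, and all four vectors $(\pm c(v),\pm1)$ are left eigenvectors. Define
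\[
\Phi(v)=\int_v^1c\quad\text{in case (G)},\qquad\Phi(v)=\Big|\int_{v_*}^vc\,\Big|\quad\text{in case (E)}.
\]
In both cases $\Phi$ is convex, with one-sided derivatives $\pm c$. Hence $W_\pm=\Phi(v)\pm u$ are convex Riemann invariants on $\Omega$. The map $(W_+,W_-)$ is at most two-to-one, so Theorem~\ref{thm:general} applies on every compact convex subset of $\Omega$.

By Lemma~\ref{lem:max}, the convex sets $\{|u|+\Phi(v)\le M\}$ are invariant. They are compact subsets of $\Omega$ in case (E). In case (G) they allow $v\to+\infty$, and we need the following.

\begin{proposition}[Absence of vacuum]\label{pro:vacuum}
For each $M\ge1$ there is a compact convex set $K_M\subset\Omega$ with the following property. Let $U$ be a smooth solution on $(0,T)$ which takes values in some compact subset of $\Omega$ and satisfies $|u|+\Phi(v)\le M$. Suppose that $v(\cdot,t)\to v_0$ in $L^1_\loc$ as $t\to0^+$, with $v_0\le M$. Then $U$ takes values in $K_M$.
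\end{proposition}

\begin{proof}
Only case (G) requires proof. Define $v_1\in(0,1)$ by $\Phi(v_1)=M$. Then $v\ge v_1$, so the characteristic speeds are bounded by $L=c(v_1)$. Let $S=\sup v$, which is finite. Since $|u|\le M-\Phi(v)$ and $\Phi$ is decreasing,
\[
2\Phi(S)-M\le W_\pm(U)\le M.
\]
Fix $x_0$ and $0<s<t_0<T$. Let $m_\pm$ be given by Proposition~\ref{pro:dini} (Dini estimate) for $W_\pm(U)$, and let $m=(m_+-m_-)/2$. Since $\p_tv+\Lambda v=\p_xu$ and $\int P_r'\,dx=0$, we have
\begin{equation}\label{eq:vformula}
v(x_0,t_0)=\big(P_{t_0-s}*v(\cdot,s)\big)(x_0)+\int_0^{t_0-s}\!\!\int P_r'(-x)\big[u(x_0+x,t_0-r)-m(r)\big]\,dx\,dr.
\end{equation}
Now $u=(W_+-W_-)/2$, so~\eqref{eq:poisson} and~\eqref{eq:dini} bound the double integral by $C(L)(M-\Phi(S))$. Letting $s\to0^+$ and taking the supremum over $(x_0,t_0)$, we find
\begin{equation}\label{eq:S}
S\le M+C(L)\big(M-\Phi(S)\big).
\end{equation}
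Because $c\to0$ at infinity, $-\Phi(S)=o(S)$ as $S\to+\infty$. Therefore $S\le S_0(p,M)$. We take $K_M=\{|u|+\Phi(v)\le M,\ v\le S_0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $M\ge1$ with $|u_0|+\Phi(v_0)\le M$ and $v_0\le M$. By Lemma~\ref{lem:max} and Proposition~\ref{pro:vacuum}, applied for each $T<T_*$, the local solution stays in $K_M$. Theorem~\ref{thm:general} gives~\eqref{eq:decay} on $(0,T_*)$, and Proposition~\ref{pro:local} gives $T_*=+\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:physical}]
By rescaling $t$, $u$, and $p$, we may assume $\nu=2$, so that $c\ge c(v_*)>1$. The pressure $\tilde p(v)=p(v)+v$ has sound speed $\sqrt{c^2-1}$, which is comparable to $c$ and has the same monotonicity. Hence $\tilde p$ satisfies (E).

Let $h_0=Hv_0$, where $\Lambda=H\p_x$ and $H$ annihilates constants. Our assumption on $v_0$ ensures that $h_0\in C_b^\infty$, and we have $h_0'=\Lambda v_0$ and $\Lambda h_0=-v_0'$. Theorem~\ref{thm:main} gives a global solution of
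\begin{equation}\label{eq:effective}
\p_tv-\p_x\tilde u+\Lambda v=0,\qquad\p_t\tilde u+\p_x\tilde p(v)+\Lambda\tilde u=0
\end{equation}
with data $(v_0,u_0+h_0)$. Let $h$ solve $\p_th+\Lambda h=\Lambda\tilde u$ with data $h_0$. Since $\Lambda^2=-\p_x^2$, both $\p_xh-\Lambda v$ and $\Lambda h+\p_xv$ solve the fractional heat equation with zero data. They are bounded on finite time intervals, so
\begin{equation}\label{eq:conjugate}
\p_xh=\Lambda v,\qquad\Lambda h=-\p_xv.
\end{equation}
Set $u=\tilde u-h$. Then $\p_tv=\p_xu$ and
\[
\p_tu+\p_xp(v)=-\p_xv-2\Lambda\tilde u+\Lambda h=-2\Lambda u,
\]
which is~\eqref{eq:physical}.

The function $h$ is given by~\eqref{eq:vformula} with $s=0$ and with $h$, $\tilde u$, $\Lambda P_r$ in place of $v$, $u$, $P_r'$. By~\eqref{eq:poisson} and~\eqref{eq:dini}, it is bounded uniformly in time. Moreover, $\p_x^kh=\Lambda\p_x^{k-1}v=O(t^{-k})$, by the inequality $\norm{\Lambda g}_{L^\infty}^2\le C\norm g_{L^\infty}\norm{g''}_{L^\infty}$. This proves the stated bounds.

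Conversely, let $(v,u)$ be any smooth solution of~\eqref{eq:physical} with the given data. Then $h=h_0+\int_0^t\Lambda u\,ds$ satisfies~\eqref{eq:conjugate}, and $(v,u+h)$ solves~\eqref{eq:effective}. Uniqueness for~\eqref{eq:effective} determines $v$ and $\tilde u=u+h$. The equation $\p_th+\Lambda h=\Lambda\tilde u$ then determines $h$, and hence $u$.
\end{proof}

\subsection*{Self-similar solutions and long-time behavior}

We continue to take $\nu=1$. Let $U$ be a smooth solution of~\eqref{eq:psystem} on $[s,t]$ with values in a compact convex set $K\subset\Omega$. For all $a\in K$,
\begin{equation}\label{eq:pointwise}
|U(x,t)-a|^3\le C_K\big(P_{t-s}*|U(\cdot,s)-a|^2\big)(x).
\end{equation}
Indeed, let $\sigma=|U(x,t)-a|$. By~\eqref{eq:decay}, we have $|U(\cdot,t)-a|\ge\sigma/2$ on an interval around $x$ of length $\sigma(t-s)/C$, and we apply~\eqref{eq:caccioppoli} centered at $x$. For a Riemann solution, we may let $s\to0^+$ and replace $U(\cdot,s)$ by $\UR$. Taking $a=\UR(x)$ then gives
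\begin{equation}\label{eq:far}
|U(x,t)-\UR(x)|^3\le C_K\,t/|x|.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:longtime}]
\textit{Step 1. Existence in case {\rm(E)}}.
Let $K\subset\Omega$ be any compact convex invariant set containing $U_\pm$. We construct $\Uss$ with values in $K$. Fix $\psi\in C_0^\infty((0,+\infty))$ with $\psi\ge\mathbf 1_{[1,2]}$, and define the convex functional
\[
\mathcal J(V)=\max_\pm\,\sup_{R>0}\int\eta(V(x)|U_\pm)\,\psi(\pm x/R)\,dx.
\]
The $L^1$ norms of $\p_x[\psi(\cdot/R)]$ and $\Lambda[\psi(\cdot/R)]$ are finite and independent of $R$. By~\eqref{eq:entropy}, there is $B>0$ such that every smooth solution with values in $K$ satisfies
\begin{equation}\label{eq:J}
\mathcal J(U(\cdot,t))\le\mathcal J(U(\cdot,s))+B(t-s),\qquad s\le t.
\end{equation}
Let $C_k$ be the constants in Theorem~\ref{thm:general}. For $\lambda>1$, let $\mathcal C_\lambda$ be the set of smooth $V\colon\R\to K$ with
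\[
\mathcal J(V)\le B,\qquad\norm{\p_x^kV}_{L^\infty}\le C_k\Big(\frac\lambda{\lambda-1}\Big)^k\quad\text{for all }k\ge1.
\]
We enlarge $B$ and $C_k$, independently of $\lambda$, so that $\mathcal C_\lambda$ contains a fixed function equal to $\UR$ for $|x|\ge1$. Then $\mathcal C_\lambda$ is non-empty, convex, and compact in $C^\infty_\loc(\R)$.

Given $V\in\mathcal C_\lambda$, let $U$ be the solution with $U(\cdot,1)=V$, and set $\mathcal S_\lambda V(x)=U(\lambda x,\lambda)$. By~\eqref{eq:J}, $\mathcal J(\mathcal S_\lambda V)=\lambda^{-1}\mathcal J(U(\cdot,\lambda))\le B$. Together with~\eqref{eq:decay}, this shows that $\mathcal S_\lambda$ maps $\mathcal C_\lambda$ to itself. By Proposition~\ref{pro:local} and~\eqref{eq:decay}, the solutions with data in $\mathcal C_\lambda$ are uniformly bounded in every $C^k(\R\times[1,\lambda])$. Compactness and uniqueness then show that $\mathcal S_\lambda$ is continuous. The Schauder--Tychonoff theorem gives a fixed point.

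By uniqueness, the corresponding solution satisfies $U_\lambda(\lambda x,\lambda t)=U_\lambda(x,t)$ for $t\ge1$, and this identity extends it to all $t>0$. The extension satisfies $\mathcal J(U_\lambda(\cdot,t))\le Bt$. By Theorem~\ref{thm:general}, it also satisfies~\eqref{eq:decay} with constants independent of $\lambda$. Along a sequence $\lambda_n\to1^+$, these solutions converge in $C^\infty_\loc(\R\times(0,+\infty))$ to a smooth solution $\Uss$. Every positive number is a limit of integer powers of $\lambda_n$, so $\Uss$ is invariant under~\eqref{eq:scaling}. Finally, $\mathcal J(\Uss(\cdot,t))\le Bt$ implies that $\Uss(\cdot,t)\to\UR$ in $L^1_\loc$ as $t\to0^+$.

\medskip
\textit{Step 2. Existence in case {\rm(G)}}.
Choose $M\ge1$ with $|u_\pm|+\Phi(v_\pm)\le M$ and $v_\pm\le M$. For $n\ge M$, let $c_n$ be smooth and non-increasing, equal to $c$ on $(0,n]$, constant on $[n+1,+\infty)$, and such that $c\le c_n\le c+c(n)$. It is obtained by cutting off $c'$. Let $p_n$ be the pressure with sound speed $c_n$ which agrees with $p$ on $(0,n]$. It satisfies (E) with $v_*=n+1$.

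Let $\Phi_n(v)=\int_v^1c_n$. The functions $\Phi_n\pm u$ are also convex Riemann invariants for $p_n$. We intersect $\{|u|+\Phi_n(v)\le M\}$ with a large compact invariant set given by (E), and apply Step~1 to the intersection. The proof of~\eqref{eq:S} applies to the resulting self-similar solution, with the same $L$ and with $\Phi_n$ in place of $\Phi$. Hence $S=\sup v$ satisfies
\[
S\le M+C(L)\big(M-\Phi(S)+c(n)S\big).
\]
Once $C(L)c(n)\le1/2$, this bounds $S$ independently of $n$. For large $n$ we have $S<n$, so the solution solves the original system. This proves (i).

\medskip
\textit{Step 3. A uniform bound for Riemann solutions}.
Let $U$ be any Riemann solution with $U_\pm\in K_0$. Let $W$ be $W_+$ or $W_-$, and set $M_0=\max(W(U_-),W(U_+))$ and $M_1=\sup W(U)$. We claim that $M_1\le M_0$.

Suppose not, and let $h=M_1-W(U)\ge0$. By~\eqref{eq:far}, there is $R$ such that $h\ge(M_1-M_0)/2$ for $|x|\ge Rt$. Fix $(x_0,t_0)$, and rescale $\R\times[t_0/2,t_0]$ to $\R\times[-1,0]$ so that $(x_0,t_0)$ becomes the origin. The lower bound on $h$ then holds outside a spatial interval of length $4R$. Lemma~\ref{lem:harnack} (Weak Harnack inequality), with $b=0$, gives
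\[
h(x_0,t_0)\ge C^{-1}(M_1-M_0)\int_{|y|>2R}P_1\,dy.
\]
The right side is independent of $(x_0,t_0)$, which contradicts $\inf h=0$.

The claim and Proposition~\ref{pro:vacuum} show that all Riemann solutions with $U_\pm\in K_0$ take values in one compact convex set $K_1$, which depends only on $K_0$ and $p$.

\medskip
\textit{Step 4. Uniqueness}.
In this step, constants depend only on $K_1$ and $p$. Let $|U_+-U_-|\le\delta$. By~\eqref{eq:pointwise} with $a=U_-$, every Riemann solution satisfies $|U-U_-|\le C\delta^{2/3}$. With $A=Df(U_-)$, the difference $Z$ of two Riemann solutions therefore solves
\[
\p_tZ+A\p_xZ+\Lambda Z=\p_xF,\qquad|F|\le C\delta^{2/3}|Z|.
\]
For $s\in(0,1)$, let $\mathcal N(s)=\sup_{x_0}\norm Z_{L^2((x_0-1,x_0+1)\times(s,1))}$. Formula~\eqref{eq:duhamel} and Lemma~\ref{lem:linear} give
\[
\mathcal N(s)\le C\norm{Z(\cdot,s)}_{L^4(\R)}+C\delta^{2/3}\mathcal N(s).
\]
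For small $\delta$, we absorb the last term. By~\eqref{eq:far}, $|Z(x,s)|\le C\min(1,s/|x|)^{1/3}$, so $\norm{Z(\cdot,s)}_{L^4}\to0$ as $s\to0^+$. Hence $Z=0$ for $t\le1$, and then for all $t$ by Proposition~\ref{pro:local}.

\medskip
\textit{Step 5. Convergence}.
Let $U_0$ be as in (ii), and let $U^{(\lambda)}(x,t)=U(\lambda x,\lambda t)$. By Theorem~\ref{thm:main}, these solutions lie in one compact convex set and satisfy~\eqref{eq:decay} uniformly in $\lambda$. By~\eqref{eq:pointwise},
\begin{equation}\label{eq:tight}
|U^{(\lambda)}(x,t)-\UR(x)|^3\le C\frac t{|x|}+C\norm{P_t*|U_0(\lambda\,\cdot)-\UR|^2}_{L^\infty}.
\end{equation}
For fixed $t>0$, the last term tends to zero as $\lambda\to+\infty$, because $U_0-\UR$ is bounded and vanishes at infinity. Every subsequential limit of $U^{(\lambda)}$ therefore satisfies~\eqref{eq:far} and is a Riemann solution. By Step~4, $U^{(\lambda)}(\cdot,1)\to\Uss(\cdot,1)$ locally uniformly. By~\eqref{eq:far} and~\eqref{eq:tight}, the convergence is uniform on $\R$. Undoing the scaling proves (ii).
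\end{proof}

\subsection*{Shock formation}

\begin{proof}[Proof of Theorem~\ref{thm:blowup}]
\textit{Step 1. The flux along the solution}.
The function~\eqref{eq:blowup} solves~\eqref{eq:system} if and only if
\begin{equation}\label{eq:profile}
yV'+\Lambda V+(f(V))'=0.
\end{equation}
The bounded harmonic extension of $V$ to the half-plane $\{z>0\}$ is
\[
\Big(\arctan\frac y{1+z}+\frac{2y}{y^2+(1+z)^2},\ \frac{1+z}{y^2+(1+z)^2}\Big).
\]
Applying $-\p_z$ at $z=0$, we find
\[
\Lambda V=\frac{(5y+y^3,\ 1-y^2)}{(1+y^2)^2},\qquad yV'+\Lambda V=\frac{(8y,\ 1-3y^2)}{(1+y^2)^2}.
\]
Let $\theta=\arctan y$, and define
\[
\Gamma(\theta)=(\theta+\sin2\theta,\ \cos^2\theta),\qquad F(\theta)=(4\cos^2\theta,\ \theta-\sin2\theta).
\]
Then $V=\Gamma(\theta)$ and $yV'+\Lambda V=-\frac d{dy}F(\theta)$. Thus~\eqref{eq:profile} holds whenever $f(\Gamma(\theta))=F(\theta)$ for $|\theta|\le\pi/2$. We also record that
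\begin{equation}\label{eq:det}
\det(\Gamma',F')=(1+2\cos2\theta)(1-2\cos2\theta)-4\sin^22\theta=-3.
\end{equation}

\textit{Step 2. Extension of the flux}.
By~\eqref{eq:det}, $\Gamma$ is an immersion. It is injective on $[-\pi/2,\pi/2]$, since its second component determines $|\theta|$ and its first has the sign of $\theta$. Hence it is an embedding on a slightly larger interval. Let $n(\theta)$ be a unit normal, and use the coordinates $\Gamma(\theta)+s\,n(\theta)$ near the arc. Define
\[
\phi=\int_0^\theta F\cdot\Gamma'\,d\theta'+s\,F(\theta)\cdot n(\theta)+\kappa s^3,
\]
and multiply by a cutoff equal to $1$ near $\Gamma([-\pi/2,\pi/2])$. The tangential and normal derivatives at $s=0$ show that $\nabla\phi(\Gamma)=F$. So $f=\nabla\phi$ satisfies~\eqref{eq:profile}. The entropy pair is $\eta=|U|^2/2$, $q=U\cdot\nabla\phi-\phi$.

On the arc, $D^2\phi$ is independent of $\kappa$ and satisfies $D^2\phi\,\Gamma'=F'$. By~\eqref{eq:det}, $\Gamma'$ is not an eigenvector of this symmetric matrix. Its eigenvalues are therefore distinct, and its unit eigenvectors $r_i$ satisfy $r_i\cdot n\ne0$. Finally, $r_i\cdot\nabla\lambda_i=D^3\phi(r_i,r_i,r_i)$ equals $6\kappa(r_i\cdot n)^3$ plus a bounded term independent of $\kappa$. For large $\kappa$, it does not vanish on the compact arc. Strict hyperbolicity and genuine nonlinearity persist in a neighborhood by continuity.
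\end{proof}

\begin{remark}[Rough data]
The constants in Theorem~\ref{thm:main} depend only on the range of the data. By mollification, every measurable $U_0$ with values in a compact subset of $\Omega$ generates a smooth solution of~\eqref{eq:psystem} on $(0,+\infty)$ which satisfies~\eqref{eq:decay}. Inequality~\eqref{eq:pointwise} with $s=0$ passes to the limit. Taking $a=U_0(x)$ shows that $U(x,t)\to U_0(x)$ as $t\to0^+$ at every Lebesgue point of $U_0$. We do not claim uniqueness in this class.
\end{remark}

\end{document}
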